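\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Motivic Rigidity Theorem}
\newtheorem*{localthm}{Local Rigidity Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Ho}{\mathrm{Ho}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Sd}{\mathrm{Sd}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
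\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator*{\colim}{colim}

\title{Rigidity of the $p$-complete motivic stable homotopy category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $p$-complete motivic stable homotopy category is rigid: its triangulated structure determines its model up to Quillen equivalence. This holds at every prime $p$ different from the characteristic, over all algebraically closed fields, all finitely generated fields, and all varieties over such fields. The proof rests on a general criterion for lifting triangulated equivalences. The same criterion shows that a Bousfield localisation of $p$-local spectra is rigid whenever the mod-$p$ Moore spectrum is local.
\end{abstract}

\maketitle

\section*{Introduction}

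Passing from a stable model category $\cC$ to its triangulated homotopy category $\Ho(\cC)$ discards the mapping spectra, the coherent diagrams and the algebraic $K$-theory. Occasionally all of this can be recovered, in the sense that every stable model category with the same triangulated homotopy category is Quillen equivalent to $\cC$. One then calls $\Ho(\cC)$ \emph{rigid}.

The basic example is the homotopy category of spectra, by a theorem of Schwede \cite{Sch07}. It leads to the question of which other stable homotopy theories are rigid. At the prime $2$, Roitzheim \cite{Roi07} proved rigidity for $E(1)$-local spectra, Ishak \cite{Ish19} for $K(1)$-local spectra, and Patchkoria \cite{Pat16} obtained an equivariant version of Schwede's theorem for finite groups. At primes which are large compared with $n$, the $E(n)$-local and $K(n)$-local homotopy categories have exotic algebraic models \cite{Fra96,Pat17,Pst21,PP21,Aam24}. On the algebraic side there are uniqueness theorems for derived categories of rings and schemes \cite{LO10,Ant18,CNS26}.

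We know of no such theorem for the motivic stable homotopy category $\SH(S)$ of Morel and Voevodsky, and the usual methods meet a difficulty at the first step. The proofs in \cite{Sch07,Roi07,Ish19} start from the universal property of spectra \cite{SS02}, which turns a single object of $\cC$ into a Quillen functor. To define a functor on $\SH(S)$ one needs a coherent diagram indexed by all smooth $S$-schemes, whereas a triangulated equivalence provides only a homotopy commutative one. For derived categories such diagrams can be made coherent because the mapping spaces between suitable generators are discrete. In the motivic setting these mapping spaces involve the motivic stable stems, which are largely unknown.

We show that after $p$-completion the coherence problem can be solved without computing any of these groups.

\begin{mainthm}
Let $k$ be a field which is algebraically closed or has cardinality at most $\aleph_1$, and let $p$ be a prime invertible in $k$. If $p=2$, assume that $k(\sqrt{-1})$ has finite $2$-cohomological dimension. Let $S$ be a separated $k$-scheme of finite type, $\cC$ a stable model category, and
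\[
\Phi\colon \Ho(\SH(S)^\wedge_p)\longrightarrow \Ho(\cC)
\]
an equivalence of triangulated categories. Then $\cC$ is Quillen equivalent to the model category of $p$-complete motivic spectra over $S$. The equivalence can be chosen to agree with $\Phi$ on the triangulated subcategory of compact objects.
\end{mainthm}

This applies to $\mathbb C$, to finite fields, and to number fields and function fields, at all primes different from the characteristic. We also prove rigidity for the $p$-complete cellular categories over $\mathbb C$ and $\mathbb R$, in which the motivic stable stems are computed. The last sentence of the theorem goes beyond rigidity: on compact objects it rules out exotic self-equivalences as well.

Our method also bears on the question, raised in \cite{Ish19}, of which homology theories give rigid localisations of spectra.

\begin{localthm}
Let $p$ be any prime and $E$ a $p$-local spectrum such that the mod-$p$ Moore spectrum is $E$-local. Then $\Ho(L_E\Sp)$ is rigid.
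\end{localthm}

The hypothesis holds for every connective $E$ with $E/p\neq 0$ \cite[Theorem 3.1]{Bou79}, such as $H\mathbb F_p$, $BP$, $ko_{(p)}$ and $\mathit{tmf}_{(p)}$. It also holds for the harmonic theory $\bigvee_{n\geq0}K(n)$ \cite[\S4]{Rav84}. It fails for $E(n)$ and $K(n)$, about which we prove nothing new. Nor do we treat the rational part of $\SH(S)$, and the whole of $\SH(\mathbb R)^\wedge_p$ is covered only under the continuum hypothesis.

Both theorems come from one criterion. Call a small stable $\infty$-category \emph{deep} if for each object $T$ there is a cofibre sequence of endofunctors $F\to\id\to W$ such that all composites $T\to FT\to T$ and $T\to WT\to T$ through the given maps vanish. Thus $WT$ retains all maps from $T$ to $T$, but is approximately left orthogonal to $T$. It is a familiar fact that orthogonality makes cones functorial \cite[1.1.9]{BBD82}. We use an approximate form of it to collapse any finite diagram to a single object, one direction at a time. Subject to a mild size condition, it follows that all the obstruction groups of Dwyer, Kan and Smith \cite{DKS89} vanish.

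For finite torsion spectra, depth follows from the theorem of Lin \cite{Lin76} and Margolis \cite{Mar74} that there are no essential maps from $H\mathbb F_p$ to a finite spectrum. We prove a motivic version of their theorem. The idea of deriving it from the infinitely many generators of the cobordism ring goes back to Ravenel's work on harmonic spectra \cite[\S4]{Rav84}. As in \cite{Ish19}, we work with mod-$p$ Moore objects, because the completed sphere is not compact.

Sections \ref{s:stable} and \ref{s:motivic} contain the definitions and the results we quote. In Section \ref{s:depth} we show that compact $p$-torsion motivic spectra form a deep category. Section \ref{s:coh} proves the vanishing of the obstruction groups for deep categories, and Section \ref{s:lift} constructs the lifted functor. These two sections use no motivic homotopy theory. The two rigidity theorems are deduced in Section \ref{s:equiv}.

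\section{Stable model categories}\label{s:stable}

Model categories are complete and cocomplete and have functorial factorisations. Two of them are \emph{Quillen equivalent} if they are joined by a zigzag of Quillen equivalences. By an $\infty$-category we mean a quasi-category \cite{HTT,HA}. A stable model category has an underlying stable $\infty$-category with the same triangulated homotopy category. The following standard argument allows us to work with the latter.

\begin{lemma}\label{l:quillen}
Two model categories whose underlying $\infty$-categories are equivalent and presentable are Quillen equivalent.
\end{lemma}

\begin{proof}
Let $\cD$ be the common $\infty$-category. Every small $\infty$-category is a localisation of an ordinary small category \cite[\S7.3]{Cis19}. Hence $\cD$ is the localisation, at a set of maps $\Theta$, of the $\infty$-category of presheaves on an ordinary small category $J$. Let $\mathcal M$ be either of the two model categories. The functor $J\to\cD$ can be rectified to a functor $J\to\mathcal M$ \cite[Theorem 7.9.8]{Cis19}. This extends to a left Quillen functor $U(J)\to\mathcal M$ on simplicial presheaves with the projective model structure \cite[Proposition 2.3]{Dug01}. The derived functor preserves colimits, so it is the localisation functor. Therefore $L_\Theta U(J)\to\mathcal M$ is a Quillen equivalence.
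\end{proof}

\begin{defi}
Let $\cD$ be a presentable stable $\infty$-category. We call $\Ho(\cD)$ \emph{rigid} if every stable $\infty$-category $\cC$ which admits a triangulated equivalence $\Ho(\cD)\simeq\Ho(\cC)$ is equivalent to $\cD$.
\end{defi}

Coproducts, compact objects and generators are detected in the homotopy category \cite[\S1.4.4]{HA}. So any such $\cC$ is cocomplete, and it is compactly generated if $\cD$ is.

\begin{notation}
We write $[A,B]$ for morphisms in a homotopy category, and $\map(A,B)$ for the mapping spectrum. The sphere spectrum is $\mathbb S$. An object is \emph{$p$-torsion} if its identity is killed by a power of $p$. An inverse system of abelian groups is \emph{pro-zero} if each of its terms receives the zero transition map from some later term.
\end{notation}

\begin{defi}\label{d:deep}
A small stable $\infty$-category $\cA$ is \emph{deep} if for every $T\in\cA$ there is a cofibre sequence $F\to\id\to W$ of exact endofunctors of $\cA$ for which both maps
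\[
[T,FT]\longrightarrow[T,T]\qquad\text{and}\qquad[WT,T]\longrightarrow[T,T]
\]
are zero.
\end{defi}

\begin{lemma}\label{l:top}
For every finite $p$-torsion spectrum $M$ there is a cofibre sequence $F\to\mathbb S\to W$ of finite spectra such that $\pi_0(F\wedge M)\to\pi_0M$ and $[W,M]\to\pi_0M$ are zero. In particular, finite $p$-torsion spectra form a deep category.
\end{lemma}

\begin{proof}
Let $B=\tau_{\leq m}\mathbb S$, with $m\geq 0$ so large that $\pi_0M\to\pi_0(B\wedge M)$ is injective. By \cite{Lin76,Mar74} we have $\map(H\mathbb F_p,M)=0$. Since $M$ is $p$-torsion, this gives $\map(B,M)=0$. Choose a cell structure on $B$ with finite skeleta $B^{(j)}$ and $B^{(0)}=\mathbb S$. The groups $[B^{(j)},M]$ are finite and their limit is zero, so they form a pro-zero tower. Take $W=B^{(j)}$ for large $j$. For the last statement take $M=\map(T,T)$ and use the functors $F\wedge-$ and $W\wedge-$.
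\end{proof}

The \emph{size} of a small stable $\infty$-category is the number of morphisms in a skeleton of its homotopy category. We need a restriction on size, but it is enough that the category be assembled from a limited number of patterns.

\begin{defi}\label{d:moderate}
A small stable $\infty$-category $\cA$ is \emph{moderate} if
\[
\cA\simeq\colim_{i\in\cI}\cA_{\pi(i)},
\]
where $\cI$ is a directed poset, $\pi\colon\cI\to\cJ$ is a functor to a category with at most $\aleph_1$ morphisms, and $j\mapsto\cA_j$ is a $\cJ$-diagram of stable $\infty$-categories of size at most $\aleph_1$ and fully faithful exact functors.
\end{defi}

There is no bound on $\cI$. Categories of size at most $\aleph_1$ are moderate, with $\cI=\cJ=\ast$.

\section{Motivic homotopy theory}\label{s:motivic}

\begin{notation}
In this section and the next, $k$ is a field and $p$ is a prime invertible in $k$. If $p=2$, we assume that $k(\sqrt{-1})$ has finite $2$-cohomological dimension. We fix a separated morphism $f\colon S\to\operatorname{Spec}k$ of finite type.
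\end{notation}

Let $\SH(S)$ be the stable $\infty$-category of motivic spectra over $S$. We write $\Sigma^{a,b}$ for the smash product with $S^{a-b}\wedge\mathbb G_m^{\wedge b}$, and refer to these functors as \emph{twists}. The twists of the suspension spectra of smooth $S$-schemes of finite type are compact generators. Let $\cA(S)\subset\SH(S)$ be the subcategory of compact $p$-torsion objects. It is the category of compact objects of the $p$-completion, and
\[
\SH(S)^\wedge_p\simeq\Ind(\cA(S)).
\]

After inverting the exponential characteristic, $\SH$ is invariant under universal homeomorphisms \cite[Theorem 2.1.1]{EK20}. Thus $\cA(S)$ does not change when $k$ is replaced by its perfect closure, and \emph{we assume that $k$ is perfect}.

Over $k$ we work in the $p$-local category $\SH(k)_{(p)}$, with unit $\one$, and omit the localisation from the notation for objects. We put $\pi_{a,b}E=[\Sigma^{a,b}\one,E]$, and $\eta\in\pi_{1,1}\one$ is the Hopf map. An object is \emph{cellular}, respectively \emph{finite cellular}, if it lies in the localising, respectively thick, subcategory generated by the twists of $\one$.

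\begin{thm}[{\cite[Theorem 3.2.1]{EK20}, \cite[Theorem 2.4.9]{BD17}}]\label{t:finite}
The compact objects of $\SH(k)_{(p)}$ are dualisable, with compact duals. For $X,Y\in\cA(S)$, the object $f_*\uHom(X,Y)$ belongs to $\cA(k)$.
\end{thm}

The first statement is due to Riou. We write $Z^\vee$ for the dual of $Z$.

Connectivity refers to Morel's homotopy $t$-structure, see \cite[\S2.1]{Hoy15}. Connective objects are closed under smash products and colimits, the functor $\Sigma^{1,1}$ is $t$-exact, and compact objects are bounded below. If $E$ is $n$-connective, then
\begin{equation}\label{e:conn}
\pi_{a,b}E=0\quad\text{for } a-b<n.
\end{equation}

The algebraic cobordism spectrum $\MGL$ is a connective, cellular $E_\infty$-ring \cite{DI05,Hoy15}. By the Thom isomorphism,
\begin{equation}\label{e:thom}
\MGL\wedge\MGL\simeq\bigoplus_\lambda\Sigma^{2|\lambda|,|\lambda|}\MGL,
\end{equation}
where $\lambda$ runs through all partitions. Let $H\mathbb Z$ be the motivic cohomology spectrum, and let $H=H\mathbb F_p$. Choose polynomial generators $x_1,x_2,\dots$ of the Lazard ring which are adequate in the sense of \cite[\S7]{Hoy15}. They give classes $x_n\in\pi_{2n,n}\MGL$, and
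\begin{equation}\label{e:hur}
x_n\longmapsto0\in\pi_{2n,n}(\MGL\wedge H)\quad\text{whenever } n=p^j-1.
\end{equation}

\begin{thm}[Hopkins--Morel, Hoyois {\cite[Theorems 3.8 and 7.12]{Hoy15}}]\label{t:hm}
The unit of $\MGL$ induces an equivalence $\tau_{\leq0}(\one/\eta)\simeq\tau_{\leq0}\MGL$, and $p$-locally
\[
\MGL/(x_1,x_2,\dots)\simeq H\mathbb Z.
\]
\end{thm}

In particular $H$ is cellular and connective, and $\tau_{\leq0}H\simeq\tau_{\leq0}(\one/(p,\eta))$.

The Hopf map is handled differently at odd primes and at $2$. For odd $p$, Morel's idempotents split $\SH(k)_{(p)}$, and likewise $\cA(S)$, into a \emph{plus part} and a \emph{minus part}. On the plus part $\eta$ acts by zero.

\begin{thm}[{\cite[Theorem 35 and Lemma 39]{Bac18}}]\label{t:real}
For odd $p$, the minus part of $\SH(k)_{(p)}$ is the category of sheaves of $p$-local spectra on the profinite space of orderings of $k$.
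\end{thm}

The \emph{very effective} spectra are generated under colimits and extensions by the suspension spectra of smooth schemes. Every compact object has a very effective twist.

\begin{thm}[{\cite[Theorem 5.1]{BH20}}]\label{t:eta}
Let $p=2$, with $k$ as above. The $2$-completion of a very effective spectrum is $\eta$-complete.
\end{thm}

Finally we need an invariance theorem of Suslin type. It is also known as rigidity, in a sense unrelated to ours.

\begin{thm}[{\cite{RO08}}]\label{t:ro}
Let $k\subset k'$ be algebraically closed fields in which $p$ is invertible. Then base change $\SH(k)^\wedge_p\to\SH(k')^\wedge_p$ is fully faithful.
\end{thm}

\section{From algebraic cobordism to depth}\label{s:depth}

Our aim is a motivic version of Lemma \ref{l:top}. A stage of the Adams tower will take the place of the Postnikov section.

\begin{notation}
An object $Z\in\cA(k)$ is \emph{admissible} if $p=2$ or $Z$ lies in the plus part. Admissible objects are closed under smashing with finite cellular objects. Let $I$ be the fibre of $\one\to H$. It is cellular and connective. We write $I^m$ for its $m$th smash power and $\one/I^m$ for the cofibre of $I^m\to\one$.
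\end{notation}

\begin{lemma}\label{l:conv}
If $Z$ is admissible, then $\pi_{0,0}(I^m\wedge Z)\to\pi_{0,0}Z$ is zero for large $m$.
\end{lemma}

\begin{proof}
Call $E$ \emph{convergent} if the tower $\{\pi_{a,b}(I^m\wedge E)\}_m$ is pro-zero for all $a,b$. The convergent objects form a thick subcategory. Let $A$ be an object of the heart on which $p$ and $\eta$ act by zero. The composite
\[
A\longrightarrow H\wedge A\longrightarrow\tau_{\leq0}(H\wedge A)\simeq\tau_{\leq0}(A/(p,\eta))
\]
is an equivalence. Hence $I\wedge A\to A$ is null, and $A$ is convergent.

Next let $E$ be bounded below, with $p$ and $\eta$ acting nilpotently. Each $\tau_{\leq n}E$ is a finite extension of shifts of such objects $A$, so it is convergent. By \eqref{e:conn}, for $n\geq a-b$ we have
\[
\pi_{a,b}(I^m\wedge E)\cong\pi_{a,b}(I^m\wedge\tau_{\leq n}E)\quad\text{for all } m.
\]
So $E$ is convergent. This applies to $E=Z/\eta^N$. It therefore suffices to find $N$ such that $\pi_{0,0}Z\to\pi_{0,0}(Z/\eta^N)$ is injective, that is, such that
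\[
\eta^N\colon\pi_{-N,-N}Z\longrightarrow\pi_{0,0}Z
\]
is zero. For odd $p$ take $N=1$.

For $p=2$, the sum of countably many copies of $Z$ is $2$-torsion, hence $2$-complete, and it has a very effective twist. By Theorem \ref{t:eta} it is $\eta$-complete. So $\lim$ and $\lim^1$ both vanish on the sum of countably many copies of the tower $\{\pi_{-N,-N}Z\}_N$. The vanishing of $\lim^1$ on this sum implies that the tower satisfies the Mittag-Leffler condition \cite{Emm96}. As its limit is zero, it is pro-zero.
\end{proof}

\begin{lemma}\label{l:regular}
Let $Z\in\cA(k)$. For all large $n$, the map
\[
x_n\colon\pi_{0,0}(\MGL\wedge Z)\longrightarrow\pi_{2n,n}(\MGL\wedge Z)
\]
is injective.
\end{lemma}

\begin{proof}
Choose $r\geq1$ such that $Z$ is $(1-r)$-connective. Put $y_i=x_i^r$ for $i\leq r$ and $y_i=x_i$ for $i>r$, and form the $\MGL$-module $\Lambda=\MGL/(y_1,y_2,\dots)$. Each $y_i$ has bidegree $(2j,j)$ with $j\geq r$, so the fibre of $\MGL\to\Lambda$ is $r$-connective. By \eqref{e:conn}, the map
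\begin{equation}\label{e:inj}
\pi_{0,0}(\MGL\wedge Z)\longrightarrow\pi_{0,0}(\Lambda\wedge Z)
\end{equation}
is injective.

The motivic cohomology of a smooth scheme vanishes in negative weights, and $Z^\vee$ is compact. Hence the groups $\pi_{*,b}(H\mathbb Z\wedge Z)=[\Sigma^{*,b}Z^\vee,H\mathbb Z]$ vanish for all large $b$. By Theorem \ref{t:hm}, $\Lambda$ is a finite extension of twists of $H\mathbb Z$. So there is $n_0\geq r$ with $\pi_{*,n}(\Lambda\wedge Z)=0$ for $n>n_0$.

Fix $n>n_0$ and let $\Lambda'=\MGL/(y_i:i\neq n)$, so that $\Lambda=\Lambda'/x_n$. In the exact sequence
\[
\pi_{2n+1,n}(\Lambda\wedge Z)\longrightarrow\pi_{0,0}(\Lambda'\wedge Z)\xrightarrow{\ x_n\ }\pi_{2n,n}(\Lambda'\wedge Z)
\]
the first group is zero, so $x_n$ is injective on the second. The injection \eqref{e:inj} factors through the second group by an $\MGL$-linear map, which proves the lemma.
\end{proof}

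\begin{defi}
Let $B$ be cellular and $E$ arbitrary. We write $B\perp E$ if every map $V\to\Sigma^{a,b}B$ from a finite cellular object factors as $V\to V'\to\Sigma^{a,b}B$, where $V'$ is finite cellular and $[V',E]\to[V,E]$ is zero.
\end{defi}

If we write $B$ as a filtered colimit of finite cellular objects $B_\alpha$, the condition says that all the systems $\{[\Sigma^{a,b}B_\alpha,E]\}_\alpha$ are pro-zero. A cofibre sequence in either variable gives a long exact sequence of these pro-groups. This proves (a) and (b) below, and (c) is immediate from the definition.
\begin{enumerate}
\item[(a)] For fixed $E$, the objects $B$ with $B\perp E$ form a localising subcategory closed under twists. It is therefore closed under smashing with cellular objects.
\item[(b)] For fixed $B$, the objects $E$ with $B\perp E$ form a thick subcategory closed under twists.
\item[(c)] Suppose that for every finite cellular $V$ there is a map $E\to E'$ with $B\perp E'$ such that $[V,E]\to[V,E']$ is injective. Then $B\perp E$.
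\end{enumerate}

The next statement is the motivic form of the theorem of Lin and Margolis.

\begin{thm}\label{t:lin}
If $Z$ is admissible, then $H\perp Z$.
\end{thm}

\begin{proof}
We first show that $H\perp\MGL\wedge Z$. Let $g\colon V\to\Sigma^{a,b}H$ be a map with $V$ finite cellular. By Lemma \ref{l:regular} for $V^\vee\wedge Z$, there is $n=p^j-1$ such that multiplication by $x_n$ is injective on $[V,\MGL\wedge Z]$. Since $H$ is a ring spectrum, \eqref{e:hur} shows that $x_n\wedge H$ is null, and hence so is $x_n\wedge g$. By compactness, $g$ factors through a map $g'\colon V\to V'$, with $V'$ finite cellular, for which
\[
x_n\wedge g'\colon\Sigma^{2n,n}V\longrightarrow\MGL\wedge V'
\]
is already null. For any $\phi\colon V'\to\MGL\wedge Z$, the product $x_n\cdot(\phi g')$ factors through $x_n\wedge g'$ and so vanishes. Therefore $\phi g'=0$, as required.

Now let $j\geq1$. By \eqref{e:thom}, $\MGL^{\wedge j}\wedge Z$ is a sum of objects $\Sigma^{2i,i}\MGL\wedge Z$, with each $i\geq 0$ occurring finitely often. For given $V$, the projection onto a large finite subsum is injective on $[V,-]$, by \eqref{e:conn}. From (b) and (c) we obtain $H\perp\MGL^{\wedge j}\wedge Z$.

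Let $J$ be the fibre of $\one\to\MGL$. The object $\one/J^m$ lies in the thick subcategory generated by the $\MGL^{\wedge j}$ with $j\geq1$, so $H\perp(\one/J^m)\wedge Z$. The map $J\to\one$ factors through $I$. Lemma \ref{l:conv} for $V^\vee\wedge Z$ thus shows that
\[
[V,Z]\longrightarrow[V,(\one/J^m)\wedge Z]
\]
is injective for large $m$. Applying (c) once more gives $H\perp Z$.
\end{proof}

\begin{prop}\label{p:deep}
Every thick subcategory $\cA\subset\cA(S)$ which is closed under twists is deep.
\end{prop}

\begin{proof}
For odd $p$, the category $\cA$ is the product of its plus and minus parts, and we may treat the factors separately. Let $T\in\cA$, and put $Z=f_*\uHom(T,T)$. By Theorem \ref{t:finite}, $Z\in\cA(k)$. For finite cellular $V$, the functor $f^*V\wedge-$ preserves $\cA$, and there are natural isomorphisms
\[
[T,f^*V\wedge T]\cong\pi_{0,0}(V\wedge Z),\qquad[f^*V\wedge T,T]\cong[V,Z].
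\]
So we need a cofibre sequence $F\to\one\to W$ of finite cellular objects for which $\pi_{0,0}(F\wedge Z)\to\pi_{0,0}Z$ and $[W,Z]\to\pi_{0,0}Z$ are zero.

Suppose that $Z$ is admissible, and choose $m$ as in Lemma \ref{l:conv}. The object $\one/I^m$ is a finite extension of the objects $H\wedge I^j$. By Theorem \ref{t:lin} and (a), we have $\one/I^m\perp Z$. Hence the unit factors as $\one\to W\to\one/I^m$, with $W$ finite cellular and $[W,Z]\to\pi_{0,0}Z$ zero. The map $F\to\one$ from the fibre factors through $I^m$, which gives the other condition.

Otherwise $p$ is odd and $Z$ lies in the minus part. A compact sheaf of spectra on a profinite space is constant, with compact value, on each member of a finite clopen partition. By Theorem \ref{t:real}, the spectrum $\map(\one,Z)$ is therefore a filtered colimit of finite sums of copies of finitely many finite $p$-torsion spectra $M_1,\dots,M_l$. Apply Lemma \ref{l:top} to $M_1\oplus\dots\oplus M_l$. Its two conclusions pass to summands, sums and filtered colimits, so they hold for $\map(\one,Z)$. Smashing the resulting cofibre sequence with $\one$ finishes the proof.
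\end{proof}

It remains to check the size condition. For large algebraically closed fields we use a construction in the style of Ehrenfeucht and Mostowski.

\begin{prop}\label{p:size}
If $k$ is algebraically closed or has cardinality at most $\aleph_1$, then $\cA(S)$ is moderate.
\end{prop}

\begin{proof}
The category of compact objects of $\SH(S)$ is obtained from smooth $S$-schemes of finite type by adjoining finite colimits, localising, taking sequential colimits and splitting idempotents. Its size is therefore at most $\max(|k|,\aleph_0)$. This settles the case $|k|\leq\aleph_1$.

Let $k$ be algebraically closed. Then $S$ is the base change of a scheme $S_0$ over a countable algebraically closed subfield $k_0$. For an algebraically closed extension $l$ of $k_0$, put $\cA_l=\cA(S_0\times_{k_0}l)$. The functor $l\mapsto\cA_l$ preserves filtered colimits, by the continuity of $\SH$ \cite[Proposition C.12]{Hoy14}. It takes every extension $l\subset l'$ to a fully faithful functor. Indeed, let $X,Y\in\cA_l$ and let $Z\in\cA(l)$ be the pushforward of $\uHom(X,Y)$. Writing $\operatorname{Spec}l'$ as a limit of smooth affine $l$-schemes $U$, we get from continuity and Theorem \ref{t:ro}
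\[
[X_{l'},Y_{l'}]\cong\colim_U\,[\Sigma^\infty_+U,Z]\cong\pi_{0,0}Z_{l'}\cong\pi_{0,0}Z\cong[X,Y].
\]

For a totally ordered set $O$, consider the field of Hahn series over $k_0$ whose value group is $\bigoplus_O\mathbb Q$ with the lexicographic order. This field is algebraically closed. Let $k_O$ be the algebraic closure inside it of $k_0(z_i:i\in O)$, where the $z_i$ are the monomials given by the basis vectors. Then $k_O$ is algebraically closed of transcendence degree $|O|$ over $k_0$. It is functorial for strictly increasing maps, and it is the union of the $k_{O'}$ with $O'\subset O$ finite.

Choose $O$ with $k_O\cong k$ over $k_0$. Let $\cI$ be the poset of finite subsets of $O$, and $\cJ$ the countable category of finite ordinals and strictly increasing maps. Let $\pi$ send a subset to its order type. The diagram $j\mapsto\cA_{k_j}$ then satisfies Definition \ref{d:moderate}.
\end{proof}

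\section{The obstruction groups}\label{s:coh}

\begin{notation}
In this section $\cA$ is a small stable $\infty$-category. We fix $t\geq0$ and write
\[
D(A,B)=D_t(A,B)=[\Sigma^tA,B]=\pi_t\Map(A,B).
\]
Posets are identified with their nerves.
\end{notation}

Let $K$ be a simplicial set and $X,X'\colon K\to\cA$ two diagrams. For an $n$-simplex $\sigma$, let $\sigma_i$ be its vertices and $\sigma_{ij}$ its edges. The Hochschild--Mitchell complex is defined by
\[
C^n(K;X,X')=\prod_{\sigma\in K_n}D(X\sigma_0,X'\sigma_n),
\]
\[
(\delta c)(\sigma)=(X\sigma_{01})^*c(d_0\sigma)+\sum_{i=1}^{n}(-1)^ic(d_i\sigma)+(-1)^{n+1}(X'\sigma_{n,n+1})_*c(d_{n+1}\sigma).
\]
Degenerate simplices are included. When $K$ comes with a map to $\cA$ and both diagrams are this map, we write $C^*(K;D)$, with cohomology $H^*(K;D)$.

\begin{lemma}\label{l:prism}
Let $K$ be a simplicial set over $\cA$, and let $u\colon L\times\Delta^1\to K$ restrict to $X$ and $X'$ at the two ends. For $c\in H^s(K;D)$ we have
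\[
u_*X^*c=u^*X'^*c\quad\text{in } H^s(L;X,X').
\]
Here $u_*$ and $u^*$ denote post- and precomposition with the components of $u$.
\end{lemma}

\begin{proof}
Represent $c$ by a cocycle. For an $(s-1)$-simplex $\sigma$ of $L$, let $h_0\sigma,\dots,h_{s-1}\sigma$ be the $s$-simplices in the standard triangulation of $\sigma\times\Delta^1$. All of them begin at $(\sigma_0,0)$ and end at $(\sigma_{s-1},1)$. So $e(\sigma)=\sum_i(-1)^ic(uh_i\sigma)$ defines a cochain in $C^{s-1}(L;X,X')$. The usual prism identities give $\delta e=u^*X'^*c-u_*X^*c$.
\end{proof}

\begin{lemma}\label{l:sd}
Let $K$ be a finite simplicial set over $\cA$ and $s\geq0$. There are a finite poset $P$ and a map $P\to K$ such that $H^s(K;D)\to H^s(P;D)$ is injective.
\end{lemma}

\begin{proof}
We claim that for every finite $L$ over $\cA$, the last vertex map $\lambda\colon\Sd L\to L$ from the barycentric subdivision induces an isomorphism on cohomology. Both sides have Mayer--Vietoris sequences for cell attachments, so we may assume that $L=\Delta^n$. Then $\Sd L$ is the poset of non-empty subsets of $[n]$, and $\lambda=\max$ has the section $\iota(j)=\{0,\dots,j\}$. There is a natural transformation $\id\to\iota\lambda$ which $\lambda$ takes to the identity. By Lemma \ref{l:prism}, $(\iota\lambda)^*$ is the identity on cohomology, and the claim follows.

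Now regard the simplices of $K$ of dimension at most $s+1$, degenerate ones included, as a finite semi-simplicial set. Let $K^+$ be the simplicial set obtained from it by freely adding degeneracies. In dimensions at most $s+1$, the map $K^+\to K$ has a section commuting with faces, so it induces an injection on $H^s$. The second subdivision of a finite semi-simplicial set is the nerve of a finite poset, and we take $P=\Sd^2K^+$.
\end{proof}

We next improve the functors provided by Definition \ref{d:deep}.

\begin{lemma}\label{l:split}
Let $\cA$ be deep and $\cX$ a finite set of objects. There are a functor $W\colon\cA\to\cA$ and a natural transformation $w\colon\id\to W$ such that, for $A,B\in\cX$:
\begin{enumerate}
\item[(i)] $w^*\colon D(WA,B)\to D(A,B)$ is zero;
\item[(ii)] $w_*\colon D(A,B)\to D(A,WB)$ has an additive retraction, natural in both variables for morphisms between objects of $\cX$.
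\end{enumerate}
\end{lemma}

\begin{proof}
Call a cofibre sequence $F\to\id\to W$ \emph{adapted} to $\cX$ if the maps $D(A,FB)\to D(A,B)$ and $D(WA,B)\to D(A,B)$ vanish for all $A,B\in\cX$. Equivalently, $D(A,B)$ injects into both $D(A,WB)$ and $D(FA,B)$. Such a sequence is obtained by applying Definition \ref{d:deep} to the sum of the objects $A$, $\Sigma^tA$ and $\Sigma^{-t}A$ for $A\in\cX$.

Choose $F_1\to\id\to W_1$ adapted to $\cX$, and then $F_2\to\id\to W_2$ adapted to $\cX\cup\Sigma^{-1}\cX\cup F_1\cX$. Let $W$ be the cofibre of $F_2F_1\to F_1\to\id$. The two maps
\[
D(A,B)\longrightarrow D(F_1A,B)\longrightarrow D(F_2F_1A,B)
\]
are injective, which gives (i). For (ii), consider the map of exact sequences
\[
\begin{tikzcd}
D(A,B)\arrow{r}{w_*}\arrow[equal]{d}&D(A,WB)\arrow{r}\arrow{d}&D(A,\Sigma F_2F_1B)\arrow{d}{0}\\
D(A,B)\arrow[hook]{r}&D(A,W_1B)\arrow{r}&D(A,\Sigma F_1B).
\end{tikzcd}
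\]
The right vertical map vanishes by the choice of $F_2$. So the middle one factors uniquely through the subgroup $D(A,B)$. This factorisation is a retraction of $w_*$, and it is natural because it is unique.
\end{proof}

\begin{defi}
Fix $s\geq1$. A map $X\colon L\to\cA$ from a finite simplicial set is \emph{negligible} if its image lies in a finite simplicial subset $K\subset\cA$ for which $X^*\colon H^s(K;D)\to H^s(L;D)$ is zero.
\end{defi}

If $X$ is negligible, then so is its composite with any map $L'\to L$ of finite simplicial sets. The following proposition is the main step in the proof.

\begin{prop}\label{p:negligible}
If $\cA$ is deep, then every map from a finite simplicial set to $\cA$ is negligible.
\end{prop}

\begin{proof}
By Lemma \ref{l:sd}, it is enough to consider finite posets. A finite poset embeds fully into a cube $[1]^r$, and a diagram on it extends to the cube by left Kan extension. So it is enough to consider cubes, and we use induction on $r$. The case $r=0$ holds because $H^s(\Delta^0;D)=0$.

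Let $P=Q\times[1]$ with $Q=[1]^{r-1}$. We regard a diagram $X\colon P\to\cA$ as a morphism $X_0\to X_1$ of $Q$-diagrams, and write $C$ for its cofibre. We shall connect $X$ to a diagram which is constant in the last direction.

\emph{Step 1: the comparison diagrams.} Let $a$ range over $P$ and $q$ over $Q$. Use Lemma \ref{l:split} to choose $w'\colon\id\to W'$ for the objects $X(a)$ and $\Sigma^{-1}C(q)$. Then choose $w''\colon\id\to W''$ for the objects $X(a)$, $W'X(a)$ and $C(q)$. Put $W=W''W'$, and let $w\colon\id\to W'\to W$ be the composite. In $Q$-diagrams, form
\[
\begin{tikzcd}
X_0\arrow{r}{w}\arrow{d}&WX_0\arrow{r}{g}\arrow{d}{g}&Y\arrow[equal]{d}\\
X_1\arrow{r}&Y\arrow[equal]{r}&Y,
\end{tikzcd}
\]
where the left square is a pushout. The cofibre of $g$ is $C$. The three columns are $P$-diagrams $X$, $X'$ and $X''$, and the two squares are morphisms
\[
X\xrightarrow{\ u\ }X'\xrightarrow{\ v\ }X''.
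\]
The diagram $X''$ factors through $Q$, so it is negligible by induction.

\emph{Step 2: the map $u_*\colon H^s(P;X,X)\to H^s(P;X,X')$ is injective.} By the pushout property, $w\colon X\to WX$ factors through $u$. The retractions of Lemma \ref{l:split}(ii),
\[
D(X(a),W''W'X(b))\longrightarrow D(X(a),W'X(b))\longrightarrow D(X(a),X(b)),
\]
are natural in $a$ and $b$. They split $w_*$, and hence $u_*$, as maps of cochain complexes.

\emph{Step 3: the map $u^*$ factors through $v_*$.} For $a\leq b$ in $P$ we construct homomorphisms
\[
\rho\colon D(X'(a),X''(b))\longrightarrow D(X(a),X'(b))
\]
satisfying $\rho v_*=u^*$ and $v_*\rho=u^*$. If $b\in Q\times\{1\}$, then $v$ is the identity at $b$, and we put $\rho=u^*$.

Otherwise $a=(q,0)$ and $b=(q',0)$. Let $\xi\in D(W''W'X_0(q),Y(q'))$. By Lemma \ref{l:split}(i) for $W''$, the restriction $w''^*\xi$ maps to zero in $D(W'X_0(q),C(q'))$. Hence
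\[
w''^*\xi=g_*\zeta\quad\text{for some }\zeta\in D(W'X_0(q),WX_0(q')).
\]
The element $\zeta$ is unique up to the image of $D(W'X_0(q),\Sigma^{-1}C(q'))$. This group is killed by $w'^*$, by Lemma \ref{l:split}(i) for $W'$. So $\rho(\xi)=w'^*\zeta$ is well defined and additive. We have $g_*\rho(\xi)=w^*\xi$. If $\xi=g_*\theta$, we may take $\zeta=w''^*\theta$, so that $\rho(\xi)=w^*\theta$. These are the two required identities.

The maps $\rho$ are compatible with pre- and postcomposition for $a'\leq a\leq b\leq b'$. If $b'\in Q\times\{0\}$, this holds because $w'$, $w''$ and $g$ are natural and $\rho$ does not depend on the choice of $\zeta$. If $b'\in Q\times\{1\}$, then $X'(b)\to X'(b')$ is the composite of $v$ with $X''(b)\to X''(b')$, and the compatibility follows from $v_*\rho=u^*$. Cochains on $P$ involve only pairs $a\leq b$, so we obtain a cochain map
\[
\rho\colon C^*(P;X',X'')\longrightarrow C^*(P;X,X')\quad\text{with }\rho v_*=u^*.
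\]

\emph{Step 4: conclusion.} Choose a finite $K\subset\cA$ which witnesses that $X''$ is negligible and contains the images of $u,v\colon P\times\Delta^1\to\cA$. For $c\in H^s(K;D)$, Lemma \ref{l:prism} and Step 3 give
\[
u_*X^*c=u^*X'^*c=\rho\,v_*X'^*c=\rho\,v^*X''^*c=0.
\]
By Step 2, $X^*c=0$.
\end{proof}

The size condition is needed only to pass from finite diagrams to the whole category.

\begin{thm}\label{t:vanish}
If $\cA$ is deep and moderate, then it is equivalent to an $\infty$-category $\cA'$ with $H^s(\cA';D_t)=0$ for all $s\geq3$ and $t\geq0$.
\end{thm}

\begin{proof}
Take data as in Definition \ref{d:moderate}, and rectify $j\mapsto\cA_j$ to a strict diagram of quasi-categories \cite[Proposition 4.2.4.4]{HTT}. We may assume that each $\cA_j$ has at most $\aleph_1$ simplices. Indeed, it deformation retracts onto a minimal model with that property \cite[\S2.3.3 and Proposition 5.4.1.2]{HTT}. Closing up the minimal models under the transition maps, the deformations and chosen inner horn fillers gives an equivalent subdiagram within the same bound. Let $\cA'$ be the colimit of the $\cA_{\pi(i)}$ in simplicial sets.

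Let $\cI'$ be the directed poset of pairs $(i,K)$ with $K\subset\cA_{\pi(i)}$ finite, where $(i,K)\leq(i',K')$ if $i\leq i'$ and $K$ is mapped into $K'$. Define the category $\cJ'$ of pairs $(j,K)$ in the same way. It has at most $\aleph_1$ morphisms, and $\pi$ induces $\pi'\colon\cI'\to\cJ'$. We have $\cA'=\colim_{\cI'}K$.

For an $n$-simplex $\sigma$ of $\cA'$, let $K_\sigma$ be its preimage in $K_n$. Then
\[
C^n(K;D)=\prod_{\sigma\in\cA'_n}\mathrm{Hom}\big(\mathbb Z[K_\sigma],D(\sigma_0,\sigma_n)\big).
\]
The groups $\mathbb Z[K_\sigma]$ are free and have colimit $\mathbb Z$. So the limit of $C^n(K;D)$ over $\cI'$ is $C^n(\cA';D)$, and its higher limits vanish. This gives a spectral sequence
\[
{\lim}^i_{\cI'}\,H^j(K;D)\Longrightarrow H^{i+j}(\cA';D).
\]
Finite simplicial sets are finitely presented, so Proposition \ref{p:negligible} shows that the system $H^j(K;D)$ is pro-zero for $j\geq1$. All derived limits of a pro-zero system vanish. Hence
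\[
H^s(\cA';D)\cong{\lim}^s_{\cI'}\,H^0(K;D).
\]

The transition functors are fully faithful and exact, so they induce isomorphisms on $D$. Thus the system $H^0(K;D)$ is pulled back along $\pi'$ from a functor $M\colon(\cJ')^{\mathrm{op}}\to\mathrm{Ab}$. Consider the flat functor $N=\colim_{x\in\cI'}\mathbb Z\cJ'(-,\pi'x)$. It has a projective resolution with terms
\[
\bigoplus_{x_0\leq\dots\leq x_n}\mathbb Z\cJ'(-,\pi'x_0).
\]
Mapping this resolution into $M$ gives the standard complex for derived limits, so $H^s(\cA';D)\cong\mathrm{Ext}^s(N,M)$. We may regard $N$ and $M$ as modules over the category ring of $\cJ'$ with a unit adjoined. Over a ring of cardinality at most $\aleph_1$, every flat module has projective dimension at most $2$ \cite{GJ81,Sim74}. So this group vanishes for $s\geq3$.
\end{proof}

\section{The lifted functor}\label{s:lift}

The following is a form of the obstruction theory of \cite{DKS89}. We include a proof in order to identify the groups with those of the previous section.

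\begin{prop}\label{p:obstruction}
Let $\cA$ and $\cC$ be stable $\infty$-categories, with $\cA$ small, and let $\Phi\colon\Ho(\cA)\to\Ho(\cC)$ be a fully faithful triangulated functor. If $H^{t+2}(\cA;D_t)=0$ for all $t\geq1$, then there is a functor $G\colon\cA\to\cC$ which induces $\Phi$ as a functor of ordinary categories.
\end{prop}

\begin{proof}
For a simplicial set $L$ over $\cA$, let $\cL(L)$ be the simplicial set of lifts of $L\to\Ho(\cA)\to\Ho(\cC)$ to $\cC$. The map $\cC\to\Ho(\cC)$ is a conservative isofibration. Hence $\cL$ takes values in Kan complexes, and it takes monomorphisms to Kan fibrations and colimits to limits. It follows that $\cL(\cA)$ is the homotopy limit of the spaces $\cL(\sigma)$ over the category of simplices $\sigma\colon\Delta^n\to\cA$.

Let $\cL_0(\sigma)\subset\cL(\sigma)$ be the subspace in which the vertices are held fixed at the objects $\Phi\sigma_i$. It suffices to show that the homotopy limit of $\cL_0$ is non-empty. By restriction to the spine,
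\[
\cL_0(\sigma)\simeq\prod_{i=1}^n\Map(\Phi\sigma_{i-1},\Phi\sigma_i)_{\Phi\sigma_{i-1,i}},
\]
where the subscript specifies a path component. These spaces are connected and simple. A diagram of such spaces has non-empty homotopy limit if $\lim^{t+1}\pi_t=0$ for all $t\geq1$ \cite{Woj87,Bou89}.

Through $\Phi$, an element of $\pi_t\cL_0(\sigma)$ assigns to each edge $\sigma_{ij}$ an element of $D_t(\sigma_i,\sigma_j)$. The values on the spine are arbitrary, and they determine the others by the Leibniz rule. In other words, $\pi_t\cL_0(\sigma)$ is naturally the group of $1$-cocycles in $C^*(\Delta^n;D_t)$. The category $[n]$ is free, so its Hochschild--Mitchell cohomology vanishes above degree $1$. We obtain an exact sequence of functors of $\sigma$,
\[
0\to\pi_t\cL_0(\sigma)\to C^1(\Delta^n;D_t)\to C^2(\Delta^n;D_t)\to\cdots.
\]
The functor $\sigma\mapsto C^m(\Delta^n;D_t)$ is the product, over $\tau\in\cA_m$, of the functors coinduced from the group $D_t(\tau_0,\tau_m)$ at the object $\tau$. So its higher limits vanish and its limit is $C^m(\cA;D_t)$. Therefore
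\[
{\lim}^{t+1}\pi_t\cL_0\cong H^{t+2}(\cA;D_t)=0.\qedhere
\]
\end{proof}

Obstruction theory does not say that the lift is exact. For this we use depth a second time.

\begin{thm}[Lifting Theorem]\label{t:lift}
Let $\cA$ be deep and moderate, and let $\cC$ be a stable $\infty$-category. Every fully faithful triangulated functor $\Phi\colon\Ho(\cA)\to\Ho(\cC)$ is isomorphic, as a triangulated functor, to $\Ho(G)$ for a fully faithful exact functor $G\colon\cA\to\cC$.
\end{thm}

\begin{proof}
By Theorem \ref{t:vanish} and Proposition \ref{p:obstruction}, we may assume that $\Phi=\Ho(G)$ as ordinary functors. Then $G$ preserves zero objects, so there is a canonical map $\alpha\colon\Sigma GT\to G\Sigma T$ for each $T\in\cA$. Let $\phi\colon\Sigma GT\to G\Sigma T$ be the isomorphism which is part of the triangulated functor $\Phi$. We claim that $\alpha=\phi$.

Choose $F\to\id\to W$ for $T$ as in Definition \ref{d:deep}. Consider the cofibre sequences
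\[
T\xrightarrow{w}WT\xrightarrow{g}\Sigma FT\xrightarrow{h}\Sigma T
\qquad\text{and}\qquad
GT\xrightarrow{Gw}GWT\xrightarrow{g'}C\xrightarrow{h'}\Sigma GT.
\]
Applying $G$ to the two pushout squares of the first sequence gives a comparison map $\beta\colon C\to G\Sigma FT$. Since $\Phi$ is triangulated, there is also a comparison map $\gamma\colon C\to G\Sigma FT$ of exact triangles. They satisfy
\[
\beta g'=Gg=\gamma g',\qquad Gh\circ\beta=\alpha h',\qquad Gh\circ\gamma=\phi h'.
\]
The first equation gives $\beta-\gamma=\psi h'$ for some $\psi\colon\Sigma GT\to G\Sigma FT$. Then $(\alpha-\phi-Gh\circ\psi)h'=0$, so
\[
\alpha-\phi=Gh\circ\psi+\chi\circ\Sigma Gw
\]
for some $\chi\colon\Sigma GWT\to G\Sigma T$. As $\Phi$ is fully faithful, the two summands correspond, up to suspension and sign, to composites $T\to FT\to T$ and $T\to WT\to T$. Both vanish by the choice of $F$ and $W$. This proves the claim.

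In particular $\alpha$ is invertible, so $G$ is exact \cite[Corollary 1.4.2.14]{HA} and induces the triangulated functor $\Phi$. An exact functor which is fully faithful on homotopy categories is fully faithful.
\end{proof}

\section{The Quillen equivalence}\label{s:equiv}

\begin{cor}\label{c:rigid}
Let $\cD$ be a compactly generated stable $\infty$-category whose subcategory $\cA$ of compact objects is deep and moderate. Then $\Ho(\cD)$ is rigid. More precisely, for every triangulated equivalence $\Phi\colon\Ho(\cD)\to\Ho(\cC)$, with $\cC$ a stable $\infty$-category, there is an equivalence $\cD\simeq\cC$ which agrees with $\Phi$ on $\Ho(\cA)$.
\end{cor}

\begin{proof}
The category $\cC$ is compactly generated, and $\Phi$ restricts to an equivalence from $\Ho(\cA)$ to the homotopy category of its compact objects $\cC^\omega$. Theorem \ref{t:lift} lifts this to an equivalence $\cA\simeq\cC^\omega$. Hence $\cD\simeq\Ind(\cA)\simeq\Ind(\cC^\omega)\simeq\cC$.
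\end{proof}

\begin{proof}[Proof of the Motivic Rigidity Theorem]
The category $\cA(S)$ is deep by Proposition \ref{p:deep} and moderate by Proposition \ref{p:size}. Apply Corollary \ref{c:rigid} to the underlying $\infty$-category of $\cC$, and then Lemma \ref{l:quillen}.
\end{proof}

\begin{rem}
The $p$-complete objects are those right orthogonal to all objects on which $p$ is invertible, so every triangulated equivalence preserves them. Under the hypotheses of the theorem, any model of the integral category $\Ho(\SH(S))$ therefore has $p$-completion equivalent to $\SH(S)^\wedge_p$.
\end{rem}

\begin{thm}
Let $k$ be $\mathbb C$ or $\mathbb R$, and let $p$ be any prime. The homotopy category of $p$-complete cellular motivic spectra over $k$ is rigid.
\end{thm}

\begin{proof}
The category in question is $\Ind(\cA)$, where $\cA$ is the thick subcategory generated by the twists of $\one/p$. By Proposition \ref{p:deep} it is deep. By Corollary \ref{c:rigid}, it is enough to show that the groups $\pi_{a,b}(\one/p)$ are countable, for then $\cA$ has countable size.

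For odd $p$, the minus part contributes at most a homotopy group of $\mathbb S/p$, by Theorem \ref{t:real}. By Lemma \ref{l:conv}, the contribution of the admissible summand of $\one/p$ embeds into $\pi_{a,b}$ of a finite extension of objects $H\wedge I^j/p$. Over these two fields $\pi_{*,*}H$ is countable. By Theorem \ref{t:hm}, $I$ is a countable colimit of finite cellular objects, since $\MGL$ is. So all these groups are countable.
\end{proof}

Bousfield localisations of spectra need not be compactly generated, and they require one further argument. We use the following form of Brown--Adams representability \cite{Nee97}. Let $\mathcal T$ be a compactly generated triangulated category whose compact objects form an essentially countable category. Then every natural transformation $[-,Y]\to[-,Y']$ of functors on compact objects is induced by a map $Y\to Y'$. Moreover, every object is the cone of a map between retracts of coproducts of compact objects.

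\begin{proof}[Proof of the Local Rigidity Theorem]
Let $\Phi\colon\Ho(L_E\Sp)\to\Ho(\cC)$ be a triangulated equivalence. Let $\cA$ be the category of finite $p$-torsion spectra, so that $\Ind(\cA)\simeq\Sp^\wedge_p$. It has countable size, it is deep by Lemma \ref{l:top}, and by hypothesis its objects are $E$-local.

\emph{Case 1: $E$ is rationally trivial.} Then every $E$-local spectrum is $p$-complete. By Theorem \ref{t:lift}, the restriction of $\Phi$ to $\Ho(\cA)$ lifts to an exact functor. This extends to an adjunction
\[
G\colon\Sp^\wedge_p\rightleftarrows\cC\colon R.
\]
For $E$-local $Y$ there are isomorphisms
\[
[A,Y]\cong[\Phi A,\Phi Y]\cong[A,R\Phi Y],
\]
natural in $A\in\Ho(\cA)$. They are induced by a map $\theta_Y\colon Y\to R\Phi Y$, which must be an equivalence. Hence $R$ is conservative and takes values in $E$-local spectra.

Let $Z$ be the coproduct in $\Sp^\wedge_p$ of objects $A_i\in\cA$. Then $GZ\simeq\coprod\Phi A_i\simeq\Phi L_EZ$. The unit $Z\to RGZ$ agrees on each $A_i$, and hence on $Z$, with the composite
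\[
Z\longrightarrow L_EZ\xrightarrow{\ \theta\ }R\Phi L_EZ.
\]
So it is an $E$-equivalence. The objects for which the unit is an $E$-equivalence form a thick subcategory, and this is therefore all of $\Sp^\wedge_p$. The restricted adjunction between $L_E\Sp$ and $\cC$ thus has an invertible unit and a conservative right adjoint. It is an equivalence.

\emph{Case 2: $E$ is not rationally trivial.} Now a $p$-local spectrum is $E$-local if and only if its $p$-completion is $E/p$-local. A map is an $E$-equivalence if and only if it is both an $E/p$-equivalence and a rational equivalence. Put $X=\Phi(\mathbb S_{(p)})$, and consider the adjunction
\[
G=X\wedge-\colon\Sp_{(p)}\rightleftarrows\cC\colon R=\map(X,-).
\]
We have $\pi_*R\Phi Y\cong\pi_*Y$, so $R$ is conservative.

The functor $\Phi$ restricts to an equivalence $\Ho(L_{E/p}\Sp)\simeq\Ho(\cC^\wedge_p)$ on $p$-complete objects. Case 1 gives an equivalence $\cC^\wedge_p\to L_{E/p}\Sp$ sending $X^\wedge_p=\Phi(\mathbb S^\wedge_p)$ to $\mathbb S^\wedge_p$. This equivalence is therefore corepresented by $X^\wedge_p$, so it is the restriction of $R$. Since $R$ commutes with $p$-completion, it takes values in $E$-local spectra, and the unit $Z\to RGZ$ is an $E/p$-equivalence for all $Z$.

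The functor $\pi_*(-)\otimes\mathbb Q$ preserves coproducts on $L_E\Sp$, because $E$-localisation is a rational equivalence. Hence $\pi_*RG(-)\otimes\mathbb Q$ is a homology theory. The unit is a rational equivalence on the sphere, and so on every $Z$. Thus it is always an $E$-equivalence, and we conclude as in Case 1.
\end{proof}

The main question left open is the rigidity of $\Ho(\SH(k))$ before completion. Theorem \ref{t:lin} concerns torsion objects, and our argument gives no information about rational motives. It would also be interesting to know whether the size condition in the Lifting Theorem can be dropped. This would settle the case of $\SH(\mathbb R)^\wedge_p$ without the continuum hypothesis.

\begin{thebibliography}{DKS89}

\bibitem[Aam24]{Aam24} T.~Aamb\o, \emph{Algebraicity in monochromatic homotopy theory}, arXiv:2403.07725.

\bibitem[Ant18]{Ant18} B.~Antieau, \emph{On the uniqueness of infinity-categorical enhancements of triangulated categories}, arXiv:1812.01526.

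\bibitem[Bac18]{Bac18} T.~Bachmann, \emph{Motivic and real \'etale stable homotopy theory}, Compos. Math. 154 (2018).

\bibitem[BH20]{BH20} T.~Bachmann and M.~J.~Hopkins, \emph{$\eta$-periodic motivic stable homotopy theory over fields}, arXiv:2005.06778.

\bibitem[BBD82]{BBD82} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BD17]{BD17} M.~Bondarko and F.~D\'eglise, \emph{Dimensional homotopy t-structures in motivic homotopy theory}, Adv. Math. 311 (2017).

\bibitem[Bou79]{Bou79} A.~K.~Bousfield, \emph{The localization of spectra with respect to homology}, Topology 18 (1979).

\bibitem[Bou89]{Bou89} A.~K.~Bousfield, \emph{Homotopy spectral sequences and obstructions}, Israel J. Math. 66 (1989).

\bibitem[CNS26]{CNS26} A.~Canonaco, A.~Neeman and P.~Stellari, \emph{Metrics on triangulated categories and their enhancements}, arXiv:2607.12865.

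\bibitem[Cis19]{Cis19} D.-C.~Cisinski, \emph{Higher categories and homotopical algebra}, Cambridge University Press, 2019.

\bibitem[Dug01]{Dug01} D.~Dugger, \emph{Universal homotopy theories}, Adv. Math. 164 (2001).

\bibitem[DI05]{DI05} D.~Dugger and D.~C.~Isaksen, \emph{Motivic cell structures}, Algebr. Geom. Topol. 5 (2005).

\bibitem[DKS89]{DKS89} W.~G.~Dwyer, D.~M.~Kan and J.~H.~Smith, \emph{Homotopy commutative diagrams and their realizations}, J. Pure Appl. Algebra 57 (1989).

\bibitem[EK20]{EK20} E.~Elmanto and A.~A.~Khan, \emph{Perfection in motivic homotopy theory}, Proc. Lond. Math. Soc. 120 (2020).

\bibitem[Emm96]{Emm96} I.~Emmanouil, \emph{Mittag-Leffler condition and the vanishing of $\varprojlim^1$}, Topology 35 (1996).

\bibitem[Fra96]{Fra96} J.~Franke, \emph{Uniqueness theorems for certain triangulated categories possessing an Adams spectral sequence}, preprint, 1996.

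\bibitem[GJ81]{GJ81} L.~Gruson and C.~U.~Jensen, \emph{Dimensions cohomologiques reli\'ees aux foncteurs $\varprojlim^{(i)}$}, Lecture Notes in Math. 867, Springer, 1981.

\bibitem[Hoy14]{Hoy14} M.~Hoyois, \emph{A quadratic refinement of the Grothendieck--Lefschetz--Verdier trace formula}, Algebr. Geom. Topol. 14 (2014).

\bibitem[Hoy15]{Hoy15} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. 702 (2015).

\bibitem[Ish19]{Ish19} J.~Ishak, \emph{Rigidity of the $K(1)$-local stable homotopy category}, Homology Homotopy Appl. 21 (2019); arXiv:1807.03175.

\bibitem[Lin76]{Lin76} T.~Y.~Lin, \emph{Duality and Eilenberg--Mac Lane spectra}, Proc. Amer. Math. Soc. 56 (1976).

\bibitem[LO10]{LO10} V.~A.~Lunts and D.~O.~Orlov, \emph{Uniqueness of enhancement for triangulated categories}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Lur09]{HTT} J.~Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.

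\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mar74]{Mar74} H.~R.~Margolis, \emph{Eilenberg--Mac Lane spectra}, Proc. Amer. Math. Soc. 43 (1974).

\bibitem[Nee97]{Nee97} A.~Neeman, \emph{On a theorem of Brown and Adams}, Topology 36 (1997).

\bibitem[Pat16]{Pat16} I.~Patchkoria, \emph{Rigidity in equivariant stable homotopy theory}, Algebr. Geom. Topol. 16 (2016).

\bibitem[Pat17]{Pat17} I.~Patchkoria, \emph{On exotic equivalences and a theorem of Franke}, Bull. Lond. Math. Soc. 49 (2017).

\bibitem[PP21]{PP21} I.~Patchkoria and P.~Pstr\c{a}gowski, \emph{Adams spectral sequences and Franke's algebraicity conjecture}, arXiv:2110.03669.

\bibitem[Pst21]{Pst21} P.~Pstr\c{a}gowski, \emph{Chromatic homotopy theory is algebraic when $p>n^2+n+1$}, Adv. Math. 391 (2021).

\bibitem[Rav84]{Rav84} D.~C.~Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. 106 (1984).

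\bibitem[Roi07]{Roi07} C.~Roitzheim, \emph{Rigidity and exotic models for the $K$-local stable homotopy category}, Geom. Topol. 11 (2007).

\bibitem[R\O08]{RO08} O.~R\"ondigs and P.~A.~\O stv\ae r, \emph{Rigidity in motivic homotopy theory}, Math. Ann. 341 (2008).

\bibitem[Sch07]{Sch07} S.~Schwede, \emph{The stable homotopy category is rigid}, Ann. of Math. 166 (2007).

\bibitem[SS02]{SS02} S.~Schwede and B.~Shipley, \emph{A uniqueness theorem for stable homotopy theory}, Math. Z. 239 (2002).

\bibitem[Sim74]{Sim74} D.~Simson, \emph{A remark on projective dimension of flat modules}, Math. Ann. 209 (1974).

\bibitem[Woj87]{Woj87} Z.~Wojtkowiak, \emph{On maps from $\operatorname{holim}F$ to $Z$}, Lecture Notes in Math. 1298, Springer, 1987.

\end{thebibliography}

\end{document}
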